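\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=2.8cm]{geometry}
\renewcommand\labelenumi{(\roman{enumi})}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\vv}{\mathrm v}
\newcommand{\ww}{\mathrm w}
\newcommand{\uu}{\mathrm u}
\newcommand{\PP}{\mathrm P}
\newcommand{\Mab}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\grad}{\mathrm{grad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Strict convexity of the weighted Mabuchi functional]{Strict convexity of the weighted Mabuchi functional along weak geodesics}
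\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weighted Mabuchi energy of a compact K\"ahler manifold is affine along the weak geodesic joining two K\"ahler potentials only if this geodesic is smooth and generated by a holomorphic vector field. This settles the equality case in Lahdili's convexity theorem. For constant weights, it proves the strict convexity conjecture of Berman--Berndtsson and Li for geodesics with K\"ahler endpoints. By an example of Berman, the assumption on the endpoints cannot be dropped. As an application, we obtain a direct proof of the uniqueness of weighted cscK metrics.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected K\"ahler manifold of complex dimension $n$, with a K\"ahler class $\alpha$ and a compact torus $\T$ in the reduced automorphism group $\mathrm{Aut}_{\rm red}(X)$. The momentum maps $m_\omega$ of the $\T$-invariant K\"ahler metrics $\omega\in\alpha$ can be normalized to have a common image, a polytope $\PP_\alpha$. Given weights $\vv\in C^\infty(\PP_\alpha,\R_{>0})$ and $\ww\in C^\infty(\PP_\alpha,\R)$, Lahdili \cite{Lah1} introduced the weighted scalar curvature
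\[
\Scal_\vv(\omega)=\vv(m_\omega)\Scal(\omega)+2\Delta_\omega\big(\vv(m_\omega)\big)+\sum_{i,j}\vv_{,ij}(m_\omega)(\xi_i,\xi_j)_\omega ,
\]
where $(\xi_i)$ is a basis of $\mathrm{Lie}(\T)$. The metric is \emph{$(\vv,\ww)$-cscK} if $\Scal_\vv(\omega)=c_{\vv,\ww}\ww(m_\omega)$, where the constant $c_{\vv,\ww}$ is determined by the data. This class contains the cscK metrics, Calabi's extremal metrics and their weighted analogues.

Fix a $\T$-invariant K\"ahler metric $\omega\in\alpha$. We denote by $\mathcal K(X,\omega)^\T$ the space of smooth $\T$-invariant functions $\phi$ with $\omega_\phi=\omega+dd^c\phi>0$, and we write $m_\phi=m_{\omega_\phi}$ and $\omega^{[k]}=\omega^k/k!$. The $(\vv,\ww)$-cscK metrics are the critical points of the weighted Mabuchi energy $\Mab_{\vv,\ww}$, whose differential is
\begin{equation}\label{dM}
(d\Mab_{\vv,\ww})_\phi(\dot\phi)=-\int_X\dot\phi\,\big(\Scal_\vv(\omega_\phi)-c_{\vv,\ww}\ww(m_\phi)\big)\,\omega_\phi^{[n]}.
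\end{equation}

Let $\Sigma=\{\tau=t+is:0<t<1\}$. The \emph{weak geodesic} $(\phi_t)_{t\in[0,1]}$ joining $\phi_0,\phi_1\in\mathcal K(X,\omega)^\T$ is the unique path with these endpoints for which $\Phi(x,\tau)=\phi_t(x)$ is bounded and satisfies
\begin{equation}\label{MA}
\Omega:=\omega+dd^c\Phi\ge0,\qquad \Omega^{n+1}=0\qquad\text{on }X\times\Sigma .
\end{equation}
By Chen \cite{Chen} and Chu--Tosatti--Weinkove \cite{CTW}, $\Phi$ is of class $C^{1,1}$ up to the boundary. In general it is not smooth \cite{LV}, and the forms $\omega_{\phi_t}$ are only known to be semipositive; see \cite{XY} on their degeneration.

Berman--Berndtsson \cite{BB} and Chen--Li--P\u aun \cite{CLP} proved that the Mabuchi energy is convex and continuous along weak geodesics. The main theorem of \cite{Lah2} is the same statement for $\Mab_{\vv,\ww}$. Convexity has since been extended in several directions, for instance to finite energy geodesics and to twisted functionals \cite{AJL,Xiao}.

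Much less is known about the equality case. Along a smooth geodesic, the Mabuchi energy is affine only if the geodesic comes from a holomorphic vector field. The same statement for weak geodesics was raised as a conjecture in \cite[Section 1.1]{BB} and appears as \cite[Conjecture 1.2]{Li1}. Berman \cite{Ber} showed that it fails on $\mathbb P^1$ if one endpoint is allowed to be a degenerate $C^{1,1}$ potential. For K\"ahler endpoints, Li proved it when both endpoints minimize the energy \cite{Li1}. He also proved it when $c_1(X)$ is zero or negative and the energy is ``$\varepsilon$-affine'', a stronger condition involving Chen's approximate geodesics \cite{Li2}. Our main result removes all of these assumptions and allows arbitrary weights.

\begin{thm}\label{main}
Let $X,\alpha,\T,\vv,\ww$ be as above and let $(\phi_t)_{t\in[0,1]}$ be the weak geodesic joining $\phi_0,\phi_1\in\mathcal K(X,\omega)^\T$. The following are equivalent.
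\begin{enumerate}
\item The function $t\mapsto\Mab_{\vv,\ww}(\phi_t)$ is affine on $[0,1]$.
\item The geodesic is smooth, the vector field $Z=\grad_{\omega_{\phi_0}}\dot\phi_0$ is real holomorphic, and
\[
\omega_{\phi_t}=\exp(tZ)^*\omega_{\phi_0},\qquad \dot\phi_t=\exp(tZ)^*\dot\phi_0\qquad\text{for all }t\in[0,1].
\]
\end{enumerate}
\end{thm}

In (ii), $\exp(tZ)$ lies in the identity component $G$ of the centralizer of $\T$ in $\mathrm{Aut}_{\rm red}(X)$. The inequalities of \cite{Lah2} are therefore strict modulo $G$.

\begin{cor}\label{strict}
If $\omega_{\phi_1}$ is not in the $G$-orbit of $\omega_{\phi_0}$, then
\[
\Mab_{\vv,\ww}(\phi_t)<(1-t)\Mab_{\vv,\ww}(\phi_0)+t\Mab_{\vv,\ww}(\phi_1)\qquad\text{for all }t\in(0,1),
\]
and $\Mab_{\vv,\ww}(\phi_1)-\Mab_{\vv,\ww}(\phi_0)>(d\Mab_{\vv,\ww})_{\phi_0}(\dot\phi_0)$.
\end{cor}

Theorem \ref{main} concerns the whole segment. We do not decide whether $\Mab_{\vv,\ww}$ can be affine on a proper subinterval without being affine on $[0,1]$.

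The difficulty is visible in Berman's example. There the manifold is cut into two pieces, each moving by a holomorphic flow, and the Monge--Amp\`ere measure does not see the hole which opens between them. One has to show that holes cannot open at $t=0$ and close again at $t=1$. We do so by proving that the scalar curvature of $\omega_{\phi_0}$ is transported to that of $\omega_{\phi_1}$.

Section \ref{s2} draws the first consequences of (i) from the Bergman kernel argument of \cite{BB}. In Section \ref{s3} we show that $\Omega^n$ is an average of holomorphic strips. For regular solutions these are the leaves of the Monge--Amp\`ere foliation \cite{BK} (see \cite{YY} for $C^2$ functions of two variables). In our situation they are obtained from the optimal $L^2$ extension theorem. Section \ref{s4} shows that almost every leaf is flat and has many nearby leaves. It uses the curvature inequality of Bedford--Burns \cite{BBu} and the totally real boundary conditions of Semmes and Donaldson \cite{Se,Do2}. In Section \ref{s5}, interpolation along nearby leaves shows that the scalar curvature continues holomorphically across each leaf, and hence is constant on it. This forces equality in the endpoint slope inequalities of \cite{BB}, a condition called ``essentially affine'' in \cite{Li2}. A second variation at $t=0$ then finishes the proof in Section \ref{s6}.

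The uniqueness of cscK and weighted extremal metrics was obtained in \cite{BB,CPZ,Lah2} by perturbing the functional. As anticipated in \cite{BB}, strict convexity makes the perturbation unnecessary. It also identifies the geodesic.

\begin{cor}\label{uniq}
Let $\ww$ have arbitrary sign. The weak geodesic joining two $\T$-invariant $(\vv,\ww)$-cscK metrics in $\alpha$ is smooth, and it is generated by a one-parameter subgroup of $G$. In particular, $(\vv,\ww)$-cscK metrics and weighted extremal metrics in $\alpha$ are unique modulo $G$.
\end{cor}

\section{Weak geodesics with affine weighted Mabuchi energy}\label{s2}

We use $dd^c=2i\partial\bar\partial$ and $\Delta_\tau=\partial_t^2+\partial_s^2$, and we put
\[
T=\Omega^{[n]},\qquad \mu_\tau=\mu_t=\omega_{\phi_t}^{[n]}=\varrho_t\,\omega^{[n]},\qquad f=\log\varrho,\qquad R=2\Ric(\omega).
\]
The current $T$ is closed and positive with bounded coefficients, and $\Omega\wedge T=0$. We write $\mu=\mu_t\,dt\,ds$ and $\mathcal N=\{\varrho>0\}\subset X\times\Sigma$.

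A \emph{chart} is a coordinate ball containing the closed unit ball $\overline\B$, together with a potential $\varphi_\omega$ of $\omega$. In a chart we set $\varphi=\varphi_\omega+\Phi$, and we scale the Lebesgue measure $dV$ so that $\mu_t=\det(\varphi_{i\bar j})\,dV$. Then
\[
\lambda:=\log\det(\varphi_{i\bar j})=f+\lambda_0,\qquad\text{where $\lambda_0$ is smooth and }dd^c\lambda_0=-R .
\]
We rely on the following three results.

\smallskip\noindent\textbf{(A)} \cite[Sections 2 and 3]{Lah2}. The Lipschitz map $m(x,\tau)=m_{\phi_t}(x)$ takes values in $\PP_\alpha$, and
\[
\Mab_{\vv,\ww}(\phi_t)=\int_Xf\,\vv(m)\mu_t-\mathcal E^{R}_\vv(\phi_t)+c_{\vv,\ww}\mathcal E_\ww(\phi_t).
\]
Here $\mathcal E_\ww(\phi_t)$ is affine on $[0,1]$. For a closed invariant $(1,1)$-form $\theta$, the energy $\mathcal E_\vv^\theta(\phi_t)$ is continuous on $[0,1]$, and $dd^c\mathcal E^\theta_\vv=\int_X\vv(m)\,\theta\wedge T$ on $\Sigma$.

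\smallskip\noindent\textbf{(B)} Let $K_k(z,p;\tau)$ be the Bergman kernel of a ball $\B'\subset\B$ for the measure $e^{-k\varphi(\cdot,\tau)}dV$. Then $\log K_k(z,z;\tau)$ is plurisubharmonic in $(z,\tau)$ \cite{Bo}. For a suitable constant $c_n$, the functions $\beta_k=c_nk^{-n}K_k(z,z;\tau)e^{-k\varphi}$ are bounded on compact subsets of $\B'$, uniformly in $k$ and $\tau$. For each $\tau$ they converge to $\det(\varphi_{i\bar j})$ in $L^1_{\rm loc}(\B')$ \cite[Theorem 2.1 and Corollary 2.2]{BB}.

\smallskip\noindent\textbf{(C)} \cite{Bl,GZ}. Let $\D\Subset\Sigma$ be a disc with centre $\tau_0$. Every square integrable holomorphic function $S_0$ on $\B$ extends from $\B\times\{\tau_0\}$ to a holomorphic function $S$ on $\B\times\D$ with
\[
\fint_\D\int_\B|S|^2e^{-k\varphi}dV\le\int_\B|S_0|^2e^{-k\varphi(\cdot,\tau_0)}dV .
\]
The extension of least norm depends linearly on $S_0$.

\smallskip
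\emph{From now until the end of Section \ref{s5} we assume that $\Mab_{\vv,\ww}(\phi_t)$ is affine on $[0,1]$.}

\begin{lem}\label{cont}
The map $t\mapsto\varrho_t$ is continuous from $[0,1]$ to $L^2(X)$.
\end{lem}
\begin{proof}
The $\varrho_t$ are uniformly bounded and weakly continuous in $t$. By (A), $\int_X\varrho_t\log\varrho_t\,\vv(m)\omega^{[n]}$ is continuous, and $\vv(m)$ is positive and continuous. Since $x\log x$ is uniformly convex on bounded intervals, weak convergence together with convergence of these integrals implies convergence in $L^2$.
\end{proof}

For constant weights, the lower bound in the next lemma is Li's gap phenomenon \cite{Li1}.

\begin{lem}\label{gap}
There is $c>0$ such that $\omega_{\phi_t}\ge c\,\omega$ almost everywhere on $\mathcal N$. Moreover, $T=0$ outside $\mathcal N$, and $dd^c(\lambda T)=0$ in every chart.
\end{lem}
\begin{proof}
Let $\psi\in C^\infty(X)$ and choose $k_0$ with $k_0\omega+dd^c\psi\ge R$. Put $F=\max(f,\psi-k_0\Phi-a)$, where $a$ is so large that $F=f$ at $t=0$ and $t=1$. By (B), in a chart $F+\lambda_0$ is the $L^1_{\rm loc}$ limit of the continuous, locally uniformly bounded functions
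\begin{equation}\label{Fk}
F_k=\max\big(\log\beta_k,\ \psi-k_0\Phi-a+\lambda_0\big),
\end{equation}
and $F_k+k\varphi$ is plurisubharmonic for $k\ge k_0$.

For $\xi\in\mathrm{Lie}(\T)$ we have $d\langle m,\xi\rangle=-\iota_\xi\Omega$, so $dm\wedge T=0$ by \eqref{MA}. Thus, for any smooth $\uu\ge0$ on $\PP_\alpha$, the current $\uu(m)T$ is closed and positive, and its product with $\Omega$ vanishes. Hence $dd^c(F_k\uu(m)T)\ge0$, and in the limit
\[
\Theta_\uu:=dd^c\big(F\uu(m)T\big)-\uu(m)R\wedge T\ge0 .
\]
By (A) and our assumption, the fibre integral of $\Theta_\vv$ is $dd^c\delta$, where $\delta(t)=\int_X(F-f)\vv(m)\mu_t$. So $\delta$ is convex. It is nonnegative, continuous by Lemma \ref{cont}, and zero at both ends. Hence $\delta=0$ and $\Theta_\vv=0$. The first equality gives $F=f$ on $\mathcal N$. As $\omega_{\phi_t}$ is bounded above, the lower bound follows. The second equality, with $\Theta_{\vv-\min\vv}\ge0$, gives $\Theta_1=0$.

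Now compare the choices $\psi$ and $0$, with the same $k_0$ and $a$. This gives $dd^c(\psi T')=0$ for every $\psi\in C^\infty(X)$, where $T'=\mathbf 1_{\mathcal N^c}T$. We have $T'\wedge d\tau\wedge d\bar\tau=0$, so $T'\wedge d\tau=0$ by positivity. Testing against products $\gamma(\tau)\psi'(x)$, we find $dd^c\psi'\wedge T'=0$ for every $\psi'\in C^\infty(X)$. Taking $\psi'$ strictly plurisubharmonic in a chart yields $T'=0$. The equation $\Theta_1=0$ now reads $dd^c(\lambda T)=0$.
\end{proof}

On $\mathcal N$ the vector field $Y=-\grad_{\omega_{\phi_t}}\dot\phi_t$ is bounded, and the kernel of $\Omega$ is spanned by $D_t=\partial_t+Y$ and $D_s=\partial_s+JY$. By Lemma \ref{gap}, $\beta\wedge T=\beta(D_t,D_s)\mu$ for every $2$-form $\beta$. Write $Du=(D_tu,D_su)$ and $Lu=dd^cu(D_t,D_s)$. Since $T$ is closed,
\begin{equation}\label{ibp}
\int D\gamma\,d\mu=0,\qquad \int Du\cdot D\gamma\,d\mu=-\int\gamma\,Lu\,d\mu
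\end{equation}
for $u\in C^{1,1}$ and compactly supported Lipschitz $\gamma$.

Let $\W$ be the space of functions which are locally $L^2(\mu)$ limits of Lipschitz functions $u_j$ such that $Du_j$ also converges in $L^2(\mu)$. By \eqref{ibp}, $D$ is well defined on $\W$. The usual product and chain rules hold, and \eqref{ibp} extends to compactly supported $\gamma$ which belong to $\W$ or are products of two elements of $\W$. By Mazur's lemma, a weak limit of functions $u_j\in\W$ with $Du_j$ locally bounded in $L^2(\mu)$ belongs to $\W$.

We call $u\in\W$ a \emph{subsolution} if $\int Du\cdot D\gamma\,d\mu\le0$ for all compactly supported $\gamma\ge0$ in $\W$. We call it a \emph{first integral} if $Du=0$. A nonnegative subsolution satisfies Caccioppoli's inequality
\begin{equation}\label{cacc}
\int\gamma^2|Du|^2d\mu\le4\int u^2|D\gamma|^2d\mu
\end{equation}
for compactly supported Lipschitz $\gamma$.

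\begin{lem}\label{harm}
In every chart, $\lambda\in\W$ and both $\lambda$ and $-\lambda$ are subsolutions.
\end{lem}
\begin{proof}
Mollify $F_k+k\varphi$, with $F_k$ as in \eqref{Fk}, and subtract $k\varphi$. Since $L\varphi=0$, we obtain locally uniformly bounded $C^{1,1}$ subsolutions converging to $\lambda$ in $L^2_{\rm loc}(\mu)$. By \eqref{cacc}, $\lambda\in\W$. The rest follows from \eqref{ibp} and $dd^c(\lambda T)=0$.
\end{proof}

\section{The Monge--Amp\`ere lamination}\label{s3}

We first show that there are many first integrals.

\begin{prop}\label{first}
There is $\rho_0>0$ with the following property. Let $\D\Subset\Sigma$ be a disc with centre $\tau_0$ and radius $\rho\le\rho_0$, and let $\psi\in C^\infty(X)$. Then there is a first integral $h$ on $X\times\D$ such that
\[
\|h-\psi\|_{L^2(\mu_\tau)}\le C\|\psi\|_{C^1}|\tau-\tau_0|\qquad\text{for almost every }\tau\in\D ,
\]
with $C$ independent of $\D$ and $\psi$.
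\end{prop}
\begin{proof}
By linearity and a fixed partition of unity, we may assume that $\psi\ge0$ is supported in the ball $\frac12\B$ of a chart. Put $\mathfrak m=\int\psi^2\mu_{\tau_0}$, and let $\D_\epsilon$ be the disc of radius $\epsilon$ about $\tau_0$.

\smallskip
\emph{Step 1: construction of $h$.} On the fibre $\B\times\{\tau_0\}$ consider the symmetric kernel
\[
\kappa_k(z,p)=c_nk^{-n}|K_k(z,p)|^2e^{-k\varphi(z)-k\varphi(p)},\qquad \int_\B\kappa_k(z,p)\,dV(z)=\beta_k(p).
\]
Let $\B'\subset\B$ be a ball containing $p$, with Bergman function $\beta_k'$. The extremal property of $\beta_k'$, applied to $K_k(\cdot,p)$, gives
\[
\int_{\B'}\kappa_k(z,p)\,dV(z)\ge\beta_k(p)^2/\beta'_k(p)\ge2\beta_k(p)-\beta_k'(p).
\]
So the mass of $\kappa_k(\cdot,p)$ outside $\B'$ is at most $(\beta'_k-\beta_k)(p)$, which tends to $0$ in $L^1_{\rm loc}(\B')$ by (B). Covering the support of $\psi$ by small balls, we get
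\begin{equation}\label{conc}
\iint|\psi^2(z)-\psi^2(p)|\,\kappa_k(z,p)\,dV(z)\,dV(p)\longrightarrow0 .
\end{equation}
Let $S_{k,p}$ be the extension of $K_k(\cdot,p)$ of least norm, and set
\[
H_k=\epsilon_k+c_nk^{-n}\int_\B\psi^2(p)\,|S_{k,p}|^2\,e^{-k\varphi(p,\tau_0)}\,dV(p),
\]
where $\epsilon_k>0$ satisfies $\epsilon_ke^{-k\varphi}\le1/k$. The function $\log H_k$ is smooth and plurisubharmonic on $\B\times\D$. By (B), (C) and \eqref{conc},
\begin{equation}\label{Hk}
\limsup_k\fint_\D\int_\B H_ke^{-k\varphi}dV\le\mathfrak m,\qquad
H_ke^{-k\varphi}\to\psi^2\det(\varphi_{i\bar j})\ \text{ in }L^1(\B\times\{\tau_0\}).
\end{equation}
Put $h_k=(H_ke^{-k\varphi-\lambda})^{1/2}$ on $\mathcal N$. By Lemma \ref{harm}, $\log h_k$ is a locally bounded subsolution. Hence so is $h_k$. We have $h_k^2\mu_\tau\le H_ke^{-k\varphi}dV$. By \eqref{Hk} and \eqref{cacc}, a subsequence converges weakly to a subsolution $h\ge0$ on $\B\times\D$ with
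\begin{equation}\label{upper}
\fint_\D\int_\B h^2\mu_\tau\le\mathfrak m .
\end{equation}

\emph{Step 2: the value at the centre.} The function
\[
b_k(\tau)=\int\psi h_k\,\mu_\tau=\int\psi\,\big(H_ke^{-k\varphi}\det(\varphi_{i\bar j})\big)^{1/2}dV
\]
is continuous by Lemma \ref{cont}, and $b_k(\tau_0)\to\mathfrak m$ by \eqref{Hk}. Since $h_k$ is a subsolution, \eqref{ibp} gives
\[
\Delta_\tau b_k\ge\int(2D\psi\cdot Dh_k+h_kL\psi)\,\mu_\tau .
\]
The right-hand side is bounded in $L^2(\D_{\rho/2})$ independently of $k$. Green's formula then gives $b_k(\tau_0)\le\fint_{\D_\epsilon}b_k+O(\epsilon)$, uniformly in $k$. In the limit,
\begin{equation}\label{lower}
\fint_{\D_\epsilon}\int\psi h\,\mu_\tau\ge\mathfrak m-O(\epsilon).
\end{equation}

\emph{Step 3: $h$ is a first integral.} We use a cut-off which expands faster than $Y$. Let $C_0\geq1$ bound the Euclidean norm of $Y$. Write $r=|\tau-\tau_0|$, and let $D_r$ be the radial component of $D$. Define
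\[
\chi_0=\min\big(1,(3-4|z|+8C_0r)_+\big),\qquad\chi=\chi_0^4,\qquad N(\epsilon)=\fint_{\D_\epsilon}\int\chi h^2\mu_\tau .
\]
Then $\chi=1$ for $|z|\le\frac12$, and $\chi=0$ for $|z|\ge\frac78$ if $\rho_0$ is small. Where $0<\chi_0<1$ we have $D_r\chi_0\ge4C_0$ and $|D\chi_0|\le12C_0$. By \eqref{lower} and the Cauchy--Schwarz inequality, $\liminf_{\epsilon\to0}N(\epsilon)\ge\mathfrak m$.

For $\epsilon<\rho'<\rho$, let $g_\epsilon(r)\ge0$ be the decreasing $C^{1,1}$ function supported in $\overline\D_{\rho'}$ with
\[
\Delta_\tau g_\epsilon=\frac{\mathbf 1_{\D_{\rho'}}}{\pi\rho'^2}-\frac{\mathbf 1_{\D_\epsilon}}{\pi\epsilon^2}.
\]
Test the subsolution $h$ against $2g_\epsilon\chi h$. Using $\int D(\chi h^2)\cdot Dg_\epsilon\,d\mu=N(\epsilon)-N(\rho')$, we get
\[
2\int g_\epsilon\chi|Dh|^2d\mu+2\int g_\epsilon h\,Dh\cdot D\chi\,d\mu+N(\epsilon)-N(\rho')+\int|g'_\epsilon|\,h^2D_r\chi\,d\mu\le0 .
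\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{energy}
N(\epsilon)+\int g_\epsilon\chi|Dh|^2d\mu\le N(\rho')+\int\Big(g_\epsilon\frac{|D\chi|^2}{\chi}-|g_\epsilon'|D_r\chi\Big)h^2d\mu .
\end{equation}
As $\epsilon\to0$, the functions $g_\epsilon$ and $|g'_\epsilon|$ increase on $\D_{\rho'}$ to $g$ and $|g'|$, where
\[
g=\frac{x^2-1-2\log x}{4\pi},\qquad |g'|=\frac{1-x^2}{2\pi r},\qquad x=r/\rho' .
\]
For a cut-off $\gamma(z)$, the function $\tau\mapsto\int\gamma^2h^2\mu_\tau$ lies in $W^{1,1}_{\rm loc}\subset L^2_{\rm loc}$. Thus $\int gh^2|D\chi|^2\chi^{-1}d\mu$ is finite, and we can let $\epsilon\to0$ in \eqref{energy} by monotone convergence.

The limit of the bracket vanishes unless $0<\chi_0<1$, and there it is at most
\[
16C_0\chi_0^2\,\big(144C_0\,g-|g'|\chi_0\big).
\]
The explicit formulas give $g/|g'|\le C\rho$ and $g^3/g'^2\le C\rho^2$. So the bracket can be positive only where $\chi_0\le C\rho$, and it is always at most $C\rho^2$, with $C$ depending only on $C_0$. If $\rho_0$ is small, the bracket is therefore at most $(1-\chi)/(2\pi\rho'^2)$. Letting $\rho'\to\rho$ and using \eqref{upper}, we obtain
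\[
\mathfrak m+\int g\chi|Dh|^2d\mu\le\fint_\D\int_\B\Big(\chi+\frac{1-\chi}2\Big)h^2\mu_\tau\le\mathfrak m-\frac12\fint_\D\int_\B(1-\chi)h^2\mu_\tau .
\]
Hence $Dh=0$ where $\chi>0$, and $h=0$ where $\chi<1$. So $h$ extends by zero to a first integral on $X\times\D$.

By \eqref{ibp}, $\int h^2\mu_\tau$ is constant, and it is at most $\mathfrak m$ by \eqref{upper}. Again by \eqref{ibp}, $\tau\mapsto\|h-\psi\|_{L^2(\mu_\tau)}$ has a Lipschitz representative, with constant $C\|\psi\|_{C^1}$. Expanding the square and using \eqref{lower}, we see that it vanishes at $\tau_0$.
\end{proof}

For a map $\ell$ from an open subset of $\Sigma$ to $X$ and a function $u$ on $X\times\Sigma$, we write $u\circ\ell$ for $\tau\mapsto u(\ell(\tau),\tau)$.

\begin{prop}\label{lam}
There is a unique measure $\nu$ on the space of holomorphic maps $\ell:\Sigma\to X$ such that
\begin{enumerate}
\item for every $\tau$, the image of $\nu$ under $\ell\mapsto\ell(\tau)$ is $\mu_\tau$;
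\item for $\nu$-almost every $\ell$, we have $\partial_t\ell=Y\circ\ell$ almost everywhere.
\end{enumerate}
Moreover, for $\nu$-almost every $\ell$, the function $\lambda\circ\ell$ agrees almost everywhere with a harmonic function, in each chart.
\end{prop}
\begin{proof}
We first work over a disc $\D'$ of radius $\rho/2\le\rho_0/2$ whose centre is at distance more than $2\rho$ from $\partial\Sigma$. Apply Proposition \ref{first} with radius $\rho$, for a countable dense set of centres in $\D'$ and a countable dense set of functions $\psi$. The resulting first integrals form a map $\pi:X\times\D'\to\R^{\mathbb N}$.

Let $\theta$ be a bounded $C^1$ function of finitely many coordinates, with bounded derivative. Then $\theta\circ\pi$ is a first integral, so $\int\theta\circ\pi\,\mu_\tau$ is constant. Thus $(\pi,\tau)$ pushes $\mu$ forward to a product measure $\nu'\otimes dt\,ds$.

Cut $\D'$ into small pieces, and use on each piece a first integral with a nearby centre. This shows that every $\psi$ is an $L^2(\mu)$ limit of functions of $(\pi,\tau)$. Hence there is a Borel map $(y,\tau)\mapsto\ell_y(\tau)$ such that
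\[
x=\ell_{\pi(x,\tau)}(\tau)\qquad\text{for $\mu$-almost every }(x,\tau).
\]
Let $u\in\W$, and apply \eqref{ibp} to $u\,\gamma(\tau)\,\theta\circ\pi$ for countably many $\gamma$ and $\theta$. We find that
\begin{equation}\label{chain}
\nabla(u\circ\ell_y)=(Du)\circ\ell_y
\end{equation}
as distributions, for $\nu'$-almost every $y$. Take for $u$ the components of a smooth embedding of $X$ in a Euclidean space. Then $\ell_y$ has a Lipschitz representative with $\partial_t\ell_y=Y\circ\ell_y$ and $\partial_s\ell_y=JY\circ\ell_y$. So it is holomorphic. The image of $\nu'$ under $y\mapsto\ell_y$ satisfies (ii), and it satisfies (i) for almost every $\tau$, hence for every $\tau$.

By Lemma \ref{harm}, $f\in\W$ and $\int Df\cdot D\gamma\,d\mu=-\int\gamma\,R\wedge T$. Replacing $\gamma$ by $\gamma(\tau)\,\theta\circ\pi$ and using \eqref{chain}, we get $dd^c(f\circ\ell_y)=\ell_y^*R$ for almost every $y$. This is the last assertion.

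Now consider any measure satisfying (i) and (ii) over a connected open subset of $\D'$. Formula \eqref{chain} holds along almost all of its maps, first for Lipschitz $u$ and then, by approximation, for $u\in\W$. So $\pi$ is constant along almost every map. The map is then the restriction of some $\ell_y$, and $y$ is distributed according to $\nu'$. This proves uniqueness.

In particular, the measures attached to two overlapping discs have the same restriction to the intersection. Cover $\Sigma$ by countably many such discs. Almost every $\ell_y$ continues analytically along every chain of them, hence to $\Sigma$ by the monodromy theorem. This defines $\nu$.
\end{proof}

We call the maps satisfying (ii) \emph{leaves}. They are uniformly Lipschitz, so they extend to $\overline\Sigma$, and (i) holds on $\partial\Sigma$ as well. By uniqueness, $\nu$ is invariant under the translations $\ell\mapsto\ell(\cdot+is)$.

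\section{Flatness of the leaves}\label{s4}

In a chart, let $q=(\varphi_i)$ and $B=(\varphi_{ij})$ be the first and second holomorphic derivatives of $\varphi$ in $z$. Let $A$ be the Hermitian matrix with $\zeta^*A\zeta=\sum\varphi_{i\bar j}\zeta_i\bar\zeta_j$. On $X\times\partial\Sigma$ these are the smooth functions computed from $\phi_0$ and $\phi_1$.

\begin{prop}\label{flat}
For $\nu$-almost every leaf $\ell$, the following hold in each chart.
\begin{enumerate}
\item For almost every $\tau$, $d\Phi$ is differentiable at $(\ell(\tau),\tau)$. The function $\dot\Phi\circ\ell$ is constant, $\varphi\circ\ell$ is harmonic and $q\circ\ell$ is holomorphic. The maps $\ell$ and $q\circ\ell$ are smooth up to $\partial\Sigma$.
\item There are holomorphic matrix functions $B_\ell$ and $U$, smooth up to $\partial\Sigma$, such that $B\circ\ell=B_\ell$ and $U^*(A\circ\ell)U=I$ almost everywhere on $\Sigma$ and everywhere on $\partial\Sigma$.
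\end{enumerate}
\end{prop}
\begin{proof}
(i) The first claim follows from Rademacher's theorem and Proposition \ref{lam}(i). The graph of $\ell$ is almost everywhere tangent to the kernel of $\Omega$. So the Lipschitz functions $q\circ\ell$ and $\varphi_\tau\circ\ell=\frac12\dot\Phi\circ\ell$ are holomorphic. The second one is real, hence constant. Also $\partial_\tau(\varphi\circ\ell)=(q\circ\ell)\cdot\partial_\tau\ell+\varphi_\tau\circ\ell$ is holomorphic.

The map $(\ell,q\circ\ell)$ sends the line $t=0$ into the graph of $z\mapsto q(z,0)$. This graph is smooth, and it is totally real because $\omega_{\phi_0}>0$. A holomorphic map which is continuous up to the boundary, with boundary values in a smooth totally real submanifold, is smooth up to the boundary \cite{Ch}. The same applies at $t=1$.

(ii) In the rest of the proof, $q$, $A$ and $B$ are evaluated along $\ell$. The functions
\[
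\varphi_r(\zeta,\tau)=r^{-2}\big[\varphi(\ell(\tau)+r\zeta,\tau)-\varphi(\ell(\tau),\tau)-2r\Re(q\cdot\zeta)\big]
\]
are plurisubharmonic, and $|\varphi_r|\le C|\zeta|^2$. As $r\to0$ they converge, for almost every $\tau$, to $Q=\zeta^*A\zeta+\Re(\zeta^TB\zeta)$. So $dd^cQ\ge0$. By Lemma \ref{gap} and Proposition \ref{lam}, $c\le A\le C$ and $\log\det A$ is harmonic.

Mollify $Q$ in $\tau$, and denote the new coefficients by $A^\delta$ and $B^\delta$. The positivity of the complex Hessian, averaged over $\zeta\mapsto e^{i\theta}\zeta$, gives
\begin{equation}\label{curv}
\zeta^*\big(A^\delta_{\tau\bar\tau}-A^\delta_{\bar\tau}(A^\delta)^{-1}A^\delta_\tau\big)\zeta\ge c'\,|B^\delta_{\bar\tau}\zeta|^2
\end{equation}
with $c'>0$ independent of $\delta$. The trace with respect to $A^\delta$ of the form on the left is $\partial_\tau\partial_{\bar\tau}\log\det A^\delta$. This is nonnegative and tends weakly to $0$, so it tends to $0$ in $L^1_{\rm loc}$. Hence $B$ is holomorphic, and $\partial_{\bar\tau}((A^\delta)^{-1}A^\delta_\tau)\to0$ in $L^1_{\rm loc}$.

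Inequality \eqref{curv} also gives $\Delta_\tau\operatorname{tr}A^\delta\ge c'|A^\delta_\tau|^2$, so $A\in W^{1,2}_{\rm loc}$. Therefore $A^{-1}A_\tau$ is holomorphic. If $U$ is an invertible holomorphic solution of $U_\tau=-A^{-1}A_\tau U$, then $U^*AU$ is constant, and we normalize it to be $I$.

It remains to study the boundary, say $t=0$. The bounded holomorphic functions $B$, $U$ and $U^{-1}$ have nontangential limits almost everywhere. Let $A^b$, $B^b$, $Q^b$ be the resulting limits of $A$, $B$, $Q$. Let $A^0$, $B^0$, $Q^0$ be the corresponding quantities computed from $\phi_0$ at $\ell(is)$.

For fixed $\zeta$, the functions $\varphi_r(\zeta,\cdot)$ are subharmonic and uniformly bounded, and on $t=0$ they converge uniformly to $Q^0$. The maximum principle gives $Q^b\le Q^0$. Averaging over $\zeta\mapsto e^{i\theta}\zeta$, we get $A^b\le A^0$. Thus the boundary value of $f\circ\ell$ is at most $f(\ell(is),0)$. On the other hand, Lemma \ref{cont} gives
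\[
\int f(\ell(t+is),t)\,d\nu(\ell)=\int_Xf\mu_t\longrightarrow\int_Xf\mu_0=\int f(\ell(is),0)\,d\nu(\ell)\qquad(t\to0).
\]
Integrate this in $s$ over bounded intervals. By dominated convergence, $\det A^b=\det A^0$ for almost every $\ell$ and $s$. Hence $A^b=A^0$, and then $Q^b\le Q^0$ forces $B^b=B^0$.

So $B$ has smooth boundary values and is smooth up to the boundary. Near a boundary point we can factor $A^0=W^*W$, with $W$ holomorphic, invertible and smooth up to the boundary (see \cite{Do1}). Then $WU$ is bounded, has bounded inverse, and has unitary boundary values. It extends by Schwarz reflection, so $U$ is smooth up to the boundary too.
\end{proof}

We call the leaves of Proposition \ref{flat} \emph{flat}. The matrix $U$ is unique up to a constant unitary factor. It therefore defines a frame of $\ell^*T^{1,0}X$ over all of $\overline\Sigma$, which we fix.

\begin{prop}\label{near}
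Let $\ell$ be a flat leaf and $p\in\C^n$. There are flat leaves $\ell_{p,r}$, defined for small $r>0$, which converge to $\ell$ as $r\to0$ and satisfy, in charts,
\[
\frac{\ell_{p,r}-\ell}{r}\to Up,\qquad \frac{q\circ\ell_{p,r}-q\circ\ell}{r}\to B_\ell Up+(U^T)^{-1}\bar p ,
\]
locally uniformly on $\overline\Sigma$.
\end{prop}
\begin{proof}
Call a \emph{patch} a rational translate $\Pi\subset\overline\Sigma$ of $[0,b]\times[-2b,2b]$ which either avoids $\partial\Sigma$ or has a long side on it. The leaves are uniformly Lipschitz. So we can fix a rational $b<\frac12$ such that, over a neighbourhood of any patch, $\ell$ and all leaves passing close to $\ell$ lie in a single chart. There we introduce the coordinate $\zeta$ by $z=\ell(\tau)+U(\tau)\zeta$, and the potential
\[
\hat\varphi=\varphi-\varphi\circ\ell-2\Re\big((q\circ\ell)\cdot U\zeta\big)-\Re\big((U\zeta)^TB_\ell\,U\zeta\big)
\]
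of $\Omega$. By Proposition \ref{flat}, $|\hat\varphi|\le C|\zeta|^2$, and
\begin{equation}\label{blow}
r^{-2}\hat\varphi(r\zeta,\tau)\to|\zeta|^2\qquad\text{for almost every $\tau\in\Sigma$ and every }\tau\in\partial\Sigma .
\end{equation}
To a flat leaf $\ell'$ we attach the holomorphic maps $\xi=r^{-1}\zeta\circ\ell'$ and $\eta=r^{-1}\hat\varphi_\zeta\circ\ell'$. They satisfy $|\eta|\le C|\xi|$. We must find leaves for which $\xi\to p$ and $\eta\to\bar p$.

\smallskip
\emph{Step 1: choice of the leaves.} Put $N=|p|+3$ and
\[
e_{r,\Pi}(\ell')=\int_{\Pi\cap\{|\xi|\le N\}}\operatorname{dist}(\tau,\partial\Sigma)\,|\partial_\tau\xi|^2\,dt\,ds .
\]
Let $\gamma(\tau)\ge0$ be smooth, supported near $\Pi$, zero on $\partial\Sigma$, and at least $\operatorname{dist}(\tau,\partial\Sigma)$ on $\Pi$. Green's formula expresses $\int\gamma\,\Delta_\tau\hat\varphi$ in terms of the values of $\hat\varphi$ on $\Sigma$ and on $\partial\Sigma$. The limit in \eqref{blow} does not depend on $\tau$, so $r^{-2}\int\gamma\,\Delta_\tau\hat\varphi(r\zeta,\cdot)\to0$, boundedly for $|\zeta|\le N$.

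Leaves are tangent to the kernel of $\Omega$. By Lemma \ref{gap}, it follows that $\Delta_\tau\hat\varphi\ge c\,|\partial_\tau(\zeta\circ\ell')|^2$ almost everywhere along almost every $\ell'$. Since $\mu_\tau$ has bounded density, we obtain
\begin{equation}\label{small}
\int e_{r,\Pi}\,d\nu=o(r^{2n}).
\end{equation}

Enumerate the patches, starting with some $\Pi_1\subset\Sigma$. Fix $\delta\in(0,1)$, and let $a_r(\ell')$ be the area of $\{\tau\in\Pi_1:|\xi-p|<\delta\}$. By \eqref{blow}, the continuity of the Monge--Amp\`ere operator and Fatou's lemma, $\liminf r^{-2n}\int a_r\,d\nu>0$. Given $j$ and $\epsilon>0$, \eqref{small} therefore provides, for all small $r$, a flat leaf with
\[
a_r>0,\qquad \sum_{i\le j}e_{r,\Pi_i}\le\epsilon\,a_r .
\]
Let $\vartheta$ be a cut-off equal to $1$ on $\{|\xi-p|\le\delta\}$ and supported in $\{|\xi-p|<2\delta\}$. Let $\bar\vartheta$ be the mean of $\vartheta\circ\xi$ over $\Pi_1$. The Poincar\'e inequality gives
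\[
(1-\bar\vartheta)^2a_r\le\int_{\Pi_1}|\vartheta\circ\xi-\bar\vartheta|^2\le C_\delta\,\epsilon\,a_r .
\]
Hence $\|1-\vartheta\circ\xi\|^2_{L^2(\Pi_1)}\le C_\delta\,\epsilon$. A diagonal argument in $\delta$, $j$ and $\epsilon$ now gives flat leaves $\ell_{p,r}$ such that
\begin{equation}\label{choice}
e_{r,\Pi}\to0\ \text{ for every patch }\Pi,\qquad \xi\to p\ \text{ in measure on }\Pi_1 .
\end{equation}

\emph{Step 2: interior convergence.} The maps $\xi$ attached to two charts differ by $O(r)$ where they are bounded. So \eqref{choice} and the Poincar\'e inequality spread the convergence in measure from one patch to the next. It follows that $\vartheta\circ\xi\to1$ in $W^{1,2}_{\rm loc}$ over all of $\Sigma$, for every $\delta$.

By Fubini's theorem, each point is the centre of circles, with radii bounded below, on which $\vartheta\circ\xi\to1$ uniformly. By the maximum principle, $\xi\to p$ locally uniformly on $\Sigma$. Then $\eta$ is locally bounded, and it tends to $\bar p$ at almost every $\tau$ by Proposition \ref{flat}. By Vitali's theorem, this convergence is also locally uniform on $\Sigma$.

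\smallskip
\emph{Step 3: a bound up to the boundary.} Consider a boundary patch, say $\Pi=[0,b]\times[-2b,2b]$. On $t=0$ we have $\hat\varphi_\zeta=\bar\zeta+E(\zeta,s)$, where $E$ is smooth and $E=O(|\zeta|^2)$. Since $\zeta\circ\ell_{p,r}$ is Lipschitz uniformly in $r$, on $t=0$ we have
\begin{equation}\label{bc}
|\eta-\bar\xi|\le Cr|\xi|^2,\qquad|\partial_s(\eta-\bar\xi)|\le C|\xi|,\qquad|\partial_s\xi|\le C/r .
\end{equation}
For holomorphic functions $\partial_t=-i\partial_s$. Also $\bar\xi\cdot\partial_s\xi+\xi\cdot\partial_s\bar\xi$ is real. Therefore, on $t=0$,
\[
\big|\partial_t(|\xi|^2+|\eta|^2)\big|=2\big|\Im(\bar\xi\cdot\partial_s\xi+\bar\eta\cdot\partial_s\eta)\big|\le C|\xi|^2 .
\]
So, for a constant $K$ independent of $r$, the subharmonic function $\Lambda=\log(1+|\xi|^2+|\eta|^2)+Kt$ satisfies $\partial_t\Lambda>0$ on $t=0$. Fix $\Lambda_0$ such that $\Lambda>\Lambda_0$ implies $|\xi|>|p|+2$. We claim that $\Lambda\le\Lambda_0$ on $[0,b]\times[-b,b]$ for small $r$.

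Suppose not. By Step 2, $|\xi|<|p|+1$ on $\Pi\cap\{t\ge b/4\}$ for small $r$. By the maximum principle, every component of $\{\Lambda>\Lambda_0\}$ in $\Pi$ reaches one of the sides $s=\pm2b$. So, up to symmetry, some path in $\{|\xi|>|p|+2\}\cap\{t<b/4\}$ crosses the square $\Pi'=[0,b]\times[b,2b]$ from $s=b$ to $s=2b$.

Let $\sigma\ge0$ be a smooth function of $\xi$, equal to $0$ for $|\xi|\le|p|+1$ and to $1$ for $|\xi|\ge|p|+2$. Let $\mathcal G$ be the Green potential of $|\Delta_\tau(\sigma\circ\xi)|$ in $\Pi'$. Then $\sigma\circ\xi+\mathcal G$ is superharmonic, nonnegative, and at least $1$ on the path. The path separates the centre $\tau_1$ of $\Pi'$ from the side $t=0$. So the value of $\sigma\circ\xi+\mathcal G$ at $\tau_1$ is at least the harmonic measure of that side, which is $\frac14$.

But $\sigma\circ\xi$ vanishes for $t\ge b/4$, and the Green function with pole $\tau_1$ is at most $Ct$ for $t\le b/4$. So this value is at most $Ce_{r,\Pi}$, which tends to $0$. This contradiction proves the claim.

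\smallskip
\emph{Step 4: convergence up to the boundary.} The harmonic map $\eta-\bar\xi$ is now bounded on $[0,b]\times[-b,b]$. By \eqref{bc}, its boundary values on $t=0$ are Lipschitz uniformly in $r$. Hence its gradient is at most $Ct^{-1/2}$ for $|s|\le b/2$ and $t\le b/2$. This gradient controls both $\partial_\tau\eta$ and $\partial_\tau\xi$. So $\xi$ and $\eta$ are equicontinuous up to the boundary, and the convergence of Step 2 extends to $t=0$. The line $t=1$ is treated in the same way.
\end{proof}

\section{The scalar curvature along the leaves}\label{s5}

Nearby leaves allow us to differentiate $B$ in the transverse directions. We will use an expression for the scalar curvature in terms of $B$, analogous to Abreu's formula \cite{Ab}.

For a smooth K\"ahler potential $\varphi$, we may replace the formal variables $(z,\bar z)$ by $(z,q)$. Then $\partial/\partial q_j=\sum_k\varphi^{j\bar k}\partial/\partial\bar z_k$, so $\sum_j\partial B_{ij}/\partial q_j=\partial_{z_i}\log\det A$, where the last derivative is taken at fixed $\bar z$. Hence
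\begin{equation}\label{abreu}
\Scal=-\sum_{i,j}\frac{\partial^2B_{ij}}{\partial q_i\,\partial q_j}.
\end{equation}
Under a change of chart $z=F(\tilde z)$, $\tilde\varphi=\varphi\circ F+2\Re H$, with $F$ and $H$ holomorphic, we have
\begin{equation}\label{change}
\tilde q=F'^Tq+H',\qquad\tilde B=F'^TBF'+q\cdot F''+H''.
\end{equation}
The last two terms of $\tilde B$ are affine in $q$. So the right-hand side of \eqref{abreu} is invariant under \eqref{change} for \emph{any} formal power series $B(z,q)$.

\begin{prop}\label{scal}
For $\nu$-almost every leaf, $\Scal(\omega_{\phi_0})(\ell(0))=\Scal(\omega_{\phi_1})(\ell(1))$.
\end{prop}
\begin{proof}
Fix a flat leaf $\ell$, and let $r$ run through the powers of $\frac12$. In a chart, put
\[
y_{p,r}=(\ell_{p,r}-\ell,\ q\circ\ell_{p,r}-q\circ\ell),\qquad B_{p,r}=B_{\ell_{p,r}} .
\]
These maps are holomorphic and continuous up to $\partial\Sigma$, and the $B_{p,r}$ are uniformly bounded. By Proposition \ref{near}, $y_{p,r}/r$ converges locally uniformly to the image of $(p,\bar p)$ under an invertible linear map of $\C^{2n}$, which depends continuously on $\tau$.

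Let $E\subset\overline\Sigma$ be a compact set which $\ell$ maps into a chart. Call $E$ \emph{regular} if there is a formal power series $\hat B(y,\tau)$ in $y\in\C^{2n}$ with the following properties. Its coefficients are continuous on $E$ and holomorphic in the interior of $E$. For every $j$ and $p$, its truncation $\hat B^{(j)}$ at degree $j$ satisfies
\[
B_{p,r}(\tau)=\hat B^{(j)}(y_{p,r}(\tau),\tau)+O(r^{j+1})\qquad\text{uniformly on }E .
\]
No nonzero polynomial vanishes at all the points $(p,\bar p)$, so $\hat B(\cdot,\tau)$ is unique. By \eqref{change}, regularity does not depend on the chart. Small intervals of $\partial\Sigma$ are regular, with $\hat B$ the Taylor series in $(z,q)$ of the smooth function $B$.

We show that regularity propagates. Let $E,E',E''$ be subsets of $\overline\Sigma$, mapped by $\ell$ into one chart, of one of the following two kinds:
\begin{itemize}
\item three concentric closed discs in $\Sigma$, of increasing radii;
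\item $E''$ is a closed half-disc with diameter $E\subset\partial\Sigma$, and $E'$ is a smaller concentric half-disc.
\end{itemize}
By the two-constants theorem, there is $\theta>0$ such that
\begin{equation}\label{two}
\sup_{E'}|F|\le\Big(\sup_E|F|\Big)^\theta\Big(\sup_{E''}|F|\Big)^{1-\theta}
\end{equation}
for every $F$ continuous on $E''$ and holomorphic inside. Suppose that $E$ is regular. We claim that $E'$ is regular.

Given $j$, choose $k$ with $\theta(k+1)\ge j+\frac32$. Choose points $p_a$ such that evaluation at the $(p_a,\bar p_a)$ is an isomorphism on the polynomials of degree at most $k$ on $\C^{2n}$. For small $r$ and $\tau\in E''$, there is a unique matrix-valued polynomial $P_r(\cdot,\tau)$ of degree at most $k$ with
\[
P_r(y_{p_a,r}(\tau),\tau)=B_{p_a,r}(\tau)\qquad\text{for all }a .
\]
Its coefficients are continuous on $E''$ and holomorphic inside. Write $\|P\|_r=\sup_{|y|\le r}|P(y)|$. After rescaling $y$ by $r$, the interpolation problem is uniformly invertible. Hence $\|P_r\|_r=O(1)$ on $E''$, and $\|P_r-\hat B^{(k)}\|_r=O(r^{k+1})$ on $E$. Consequently, for each $p$, both
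\[
\|P_r-P_{r/2}\|_r\qquad\text{and}\qquad|B_{p,r}-P_r(y_{p,r})|
\]
are $O(1)$ on $E''$ and $O(r^{k+1})$ on $E$. By \eqref{two}, both are $O(r^{j+3/2})$ on $E'$.

In particular, the coefficients of degree $i$ of $P_r-P_{r/2}$ are $O(r^{j+3/2-i})$ on $E'$. Summing over $r$, we see that the coefficients of $P_r$ of degree $i\le j+1$ converge uniformly on $E'$, at the rate $r^{j+3/2-i}$. Those of degree $i\ge j+2$ are $O(r^{j+3/2-i})$. Let $\hat B^{(j)}$ be the limit of the part of $P_r$ of degree at most $j$. Then $\|P_r-\hat B^{(j)}\|_r=O(r^{j+1})$ on $E'$, which gives the required expansion. By uniqueness, the polynomials $\hat B^{(j)}$ are truncations of one series. The claim follows.

Starting from $\partial\Sigma$ and using chains of discs, we conclude that every point of $\overline\Sigma$ has a regular neighbourhood. The function
\[
\mathcal S_\ell(\tau)=-\sum_{i,j}\frac{\partial^2\hat B_{ij}}{\partial q_i\,\partial q_j}(0,\tau)
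\]
is independent of the chart. It is holomorphic on $\Sigma$ and continuous on $\overline\Sigma$. By \eqref{abreu}, it equals $\Scal(\omega_{\phi_0})\circ\ell$ on $t=0$ and $\Scal(\omega_{\phi_1})\circ\ell$ on $t=1$. These values are real, so $\mathcal S_\ell$ extends by reflection to an entire function of period $2$.

The Taylor coefficients of $\mathcal S_\ell$ at $0$ are determined by $s\mapsto\Scal(\omega_{\phi_0})(\ell(is))$. Hence $\ell\mapsto\max_{0\le t\le1}|\mathcal S_\ell(t)|$ is a finite measurable function, and translating $\ell$ translates $\mathcal S_\ell$. The measure $\nu$ is finite and translation invariant. By Poincar\'e recurrence, for almost every $\ell$ the function $\mathcal S_\ell$ is bounded on a sequence of segments $[0,1]+is_j$, $j\in\mathbb Z$, with $s_j\to\pm\infty$ as $j\to\pm\infty$. It is also bounded on $\partial\Sigma$. By the maximum principle it is bounded on $\Sigma$, hence on $\C$. So it is constant.
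\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

If (ii) holds, the integrand of \eqref{dM} at time $t$ is the pull-back by $\exp(tZ)$ of the integrand at time $0$. So $\Mab_{\vv,\ww}(\phi_t)$ has constant derivative.

Conversely, assume (i). For $i=0,1$ write $\omega_i=\omega_{\phi_i}$ and $R_i=2\Ric(\omega_i)$, and put
\[
\mathcal H_i(t)=\int_X\log\Big(\frac{\mu_t}{\mu_i}\Big)\mu_t,\qquad e_i(t)=\int_X\dot\phi_t\,R_i\wedge\omega_{\phi_t}^{[n-1]} .
\]
These functions are continuous on $[0,1]$, and $e_i$ is the derivative of $\mathcal E^{R_i}_1(\phi_t)$. Let $u=\dot\phi_0$, a Lipschitz function on $X$.

\begin{lem}\label{slope}
The function $\mathcal H_0$ is of class $C^2$ on $[0,1]$, and $\mathcal H_0(0)=\mathcal H_0'(0)=0$.
\end{lem}
\begin{proof}
By Lemma \ref{gap}, $dd^c(\log(\mu_t/\mu_i)\,T)=R_i\wedge T$. Integrating over the fibres and using (A) with weight $1$, we get
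\begin{equation}\label{second}
\mathcal H_i''(t)=e_i'(t)=\int R_i\big(\partial_t\ell(t),J\partial_t\ell(t)\big)\,d\nu(\ell)
\end{equation}
as distributions. The right-hand side is continuous on $[0,1]$, by Proposition \ref{flat} and dominated convergence. So $\mathcal H_i$ is $C^2$ and $\mathcal H_i'-e_i$ is constant.

For every smooth function $\psi$ on $X$,
\begin{equation}\label{var}
\frac d{dt}\int_X\psi\,\mu_t=\int_X\dot\phi_t\,dd^c\psi\wedge\omega_{\phi_t}^{[n-1]} .
\end{equation}
Take $\psi=\log(\mu_1/\mu_0)$, so that $dd^c\psi=R_0-R_1$. Then \eqref{var} reads $\mathcal H_0'-\mathcal H_1'=e_0-e_1$. So the two constants $\mathcal H_i'-e_i$ agree, and
\[
\mathcal H_0'(0)-\mathcal H_1'(1)=e_0(0)-e_1(1)=\int_X\dot\phi_0\,\Scal(\omega_0)\,\mu_0-\int_X\dot\phi_1\,\Scal(\omega_1)\,\mu_1 .
\]
Write both integrals over the space of leaves. Since $\dot\Phi$ is constant along almost every leaf, Proposition \ref{scal} shows that they are equal. Finally, $\mathcal H_i\ge0$ and $\mathcal H_i(i)=0$, so $\mathcal H_0'(0)\ge0\ge\mathcal H_1'(1)$. Hence both derivatives vanish.
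\end{proof}

\begin{lem}\label{speed}
For $\nu$-almost every leaf, $\partial_t\ell(0)=-(\grad_{\omega_0}u)(\ell(0))$.
\end{lem}
\begin{proof}
We may assume that $\ell$ is flat and that $u$ is differentiable at $\ell(0)$. Since $\dot\Phi$ is constant along flat leaves,
\[
u(\ell_{p,r}(0))-u(\ell(0))=\dot\phi_t(\ell_{p,r}(\tau))-\dot\phi_t(\ell(\tau)).
\]
Divide by $r$ and let $r\to0$. Regarding $Up$ as a real tangent vector, we get for almost every $\tau$
\[
du(U(0)p)=d\dot\phi_t(U(\tau)p)=-\big(\partial_t\ell(\tau),U(\tau)p\big)_{\omega_{\phi_t}} .
\]
By Proposition \ref{flat}, the metric along $\ell$ is continuous up to the boundary. It remains to let $\tau\to0$.
\end{proof}

We can now conclude. Below, gradients, covariant derivatives and the Ricci tensor are those of $\omega_0$. By \eqref{second} and the two lemmas,
\[
\mathcal H_0(t)=t^2\int_X\Ric(\grad\,u,\grad\,u)\,\mu_0+o(t^2).
\]
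On the other hand, $x\log x-x\ge xy-e^y$ for $x\ge0$ and $y\in\R$. Together with \eqref{var}, this gives for every smooth $\psi$
\[
\mathcal H_0(t)\ge t\int_X\psi\,\mu_t-\int_X(e^{t\psi}-1)\,\mu_0=-t^2\int_X\Big(u\,\Delta_{\omega_0}\psi+\frac{\psi^2}2\Big)\mu_0+o(t^2),
\]
where $\Delta_{\omega_0}$ is the nonnegative Laplacian. Comparing the coefficients of $t^2$ and taking the supremum over $\psi$, we find that $\Delta_{\omega_0}u\in L^2$ and
\[
\int_X(\Delta_{\omega_0}u)^2\mu_0\le2\int_X\Ric(\grad\,u,\grad\,u)\,\mu_0 .
\]
Thus $u\in W^{2,2}$, and the Bochner--Lichnerowicz identity applies to $u$ by density:
\[
2\int_X|(\nabla du)^-|^2\mu_0=\int_X\big[(\Delta_{\omega_0}u)^2-2\Ric(\grad\,u,\grad\,u)\big]\mu_0\le0 .
\]
Here $(\nabla du)^-$ is the $J$-anti-invariant part of the Hessian. Therefore $Z=\grad\,u$ is real holomorphic, and $u$ is smooth.

By Lemma \ref{speed} and the translation invariance of $\nu$, for almost every leaf the holomorphic section $\partial_t\ell+Z\circ\ell$ of $\ell^*TX$ vanishes on the line $t=0$. So it vanishes identically, and $\ell(t)=\exp(-tZ)(\ell(0))$. As $\dot\Phi$ is constant along $\ell$, we get $\dot\phi_t=\exp(tZ)^*u$ almost everywhere, hence everywhere. In particular the geodesic is smooth. Finally, $\mathcal L_Z\omega_0=dd^cu$ gives
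\[
\frac d{dt}\exp(tZ)^*\omega_0=\exp(tZ)^*dd^cu=dd^c\dot\phi_t ,
\]
so $\omega_{\phi_t}=\exp(tZ)^*\omega_0$. This is (ii).\qed

\section{Uniqueness of weighted cscK metrics}

Write $M(t)=\Mab_{\vv,\ww}(\phi_t)$. By \cite[Theorem 1 and Section 4]{Lah2}, $M$ is convex and continuous on $[0,1]$, and
\begin{equation}\label{subslope}
(d\Mab_{\vv,\ww})_{\phi_0}(\dot\phi_0)\le M'(0^+),\qquad M'(1^-)\le(d\Mab_{\vv,\ww})_{\phi_1}(\dot\phi_1).
\end{equation}
In Theorem \ref{main}(ii), the field $Z$ is $\T$-invariant, and it has zeros because it is a gradient. So $\exp(tZ)\in G$.

\begin{proof}[Proof of Corollary \ref{strict}]
By convexity and \eqref{subslope}, both inequalities hold in the weak form, and equality in either one forces $M$ to be affine. Theorem \ref{main} would then give $\omega_{\phi_1}=\exp(Z)^*\omega_{\phi_0}$, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{uniq}]
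If both endpoints are $(\vv,\ww)$-cscK, then \eqref{subslope} gives $M'(0^+)\ge0\ge M'(1^-)$. So $M$ is constant and Theorem \ref{main} applies. A weighted extremal metric is $(\vv,\ell_{\rm ext}\ww)$-cscK for an affine function $\ell_{\rm ext}$ depending only on the data \cite{Lah1}, so this case is included.
\end{proof}

\end{document}
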